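\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\asi}{\textnormal{asi}}
\newcommand{\fasi}{\textnormal{fasi}}
\newcommand{\res}{\upharpoonright}

\title{Borel K\H{o}nig and Brooks theorems for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a countable amenable group act in a Borel way on a Polish space, and let $G$ be a Borel subgraph of the Schreier graph of a finite set of group elements. We prove that $G$ has a Borel edge coloring with $\Delta(G)+1$ colors if it has no odd cycles, and with $\Delta(G)+2$ colors in general. We also prove a Borel version of Brooks' theorem for $G$. No null or meager set is discarded. The same results hold whenever a fractional version of the asymptotic separation index is finite. In particular, the index in the K\H{o}nig theorem of Bowen and Weilacher can be replaced by $1$.
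\end{abstract}

\maketitle

\section{Introduction}

Three classical theorems improve on the greedy bounds for coloring a graph $G$ of maximum degree $\Delta=\Delta(G)$. K\H{o}nig's theorem colors the edges with $\Delta$ colors when $G$ is bipartite, and Vizing's theorem colors them with $\Delta+1$ colors in general. Brooks' theorem colors the vertices with $\Delta$ colors when $\Delta\geq 3$ and $G$ contains no $K_{\Delta+1}$. Compactness extends all three to infinite graphs, but gives no control over the definability of the colorings.

Descriptive combinatorics asks when the colorings can be made Borel. For a Borel graph $G$ on a Polish space $X$, let $\chi_B(G)$ and $\chi'_B(G)$ be the least numbers of colors in a Borel proper coloring of its vertices and of its edges. Throughout, $G$ has finite maximum degree, and \emph{bipartite} means having no odd cycles. Graphs are simple, while multigraphs may have parallel edges but no loops.

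Kechris, Solecki, and Todorcevic \cite{KST} proved the greedy bounds $\chi_B(G)\leq\Delta+1$ and $\chi'_B(G)\leq 2\Delta-1$. Marks \cite{Marks} showed that acyclic graphs attain both, and such examples can even be hyperfinite \cite{hyp}. If a null set may be discarded, then Brooks' theorem \cite{CMT} and Vizing's theorem \cite{CLP,GP,Grebik} hold again. Purely Borel results have required geometric hypotheses. One is subexponential growth, under which both of these theorems hold \cite{Ber,BD}. Another is finiteness of the asymptotic separation index $\asi(G)$ of \cite{dim}. Under this hypothesis Bowen and Weilacher \cite{BW} proved $\chi'_B(G)\leq\Delta+\asi(G)$ for bipartite $G$, and Qian and Weilacher \cite{QW} proved $\chi'_B(G)\leq\Delta+1+\asi(G)$ in general. Bernshteyn and Weilacher \cite{BeW} obtained Brooks' theorem and the bound $\chi'_B(G)\leq(1+o(1))\Delta$. See \cite{BBW} for recent results on multigraphs.

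Neither hypothesis is known to cover the actions of amenable groups. These groups can have exponential growth, and to our knowledge it is open whether their Schreier graphs always have finite asymptotic separation index, or are always hyperfinite (see \cite{dim,GMRS}). We show that the coloring problems can be solved without settling these questions. Say that $G$ is \emph{carried} by an action $\Gamma\curvearrowright X$ if there is a finite $S\subset\Gamma$ such that every edge of $G$ joins some $x$ to a point of $Sx$. The action need not be free.

\begin{theorem}\label{konig}
Let $G$ be a bipartite Borel multigraph carried by a Borel action of a countable amenable group. Then $\chi'_B(G)\leq\Delta(G)+1$.
\end{theorem}

An irrational rotation of the circle shows that the extra color is needed already for $\mathbb{Z}$. Without bipartiteness we have the following.

\begin{theorem}\label{vb}
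Let $G$ be a Borel graph of maximum degree $\Delta$ carried by a Borel action of a countable amenable group. Then $\chi'_B(G)\leq\Delta+2$. If $\Delta\geq3$ and $G$ contains no $K_{\Delta+1}$, then $\chi_B(G)\leq\Delta$.
\end{theorem}

We know of no earlier improvement on the greedy bounds that applies to all amenable groups. The method also removes the index from the bound in \cite{BW}.

\begin{theorem}\label{asi}
Let $G$ be a bipartite Borel multigraph with $\asi(G)<\infty$. Then $\chi'_B(G)\leq\Delta(G)+1$.
\end{theorem}

These are all cases of one theorem. Let $G^{\leq r}$ be the graph joining distinct points at $G$-distance at most $r$, and call a graph \emph{component finite} if its connected components are finite. For $s\in\omega$, say that $G$ has \emph{fractional asymptotic separation index} at most $s$, written $\fasi(G)\leq s$, if for every $r$ there are $n\geq1$ and Borel sets $U_1,\dots,U_n\subset X$ such that each $G^{\leq r}\res U_i$ is component finite and each point lies in at least $n/(s+1)$ of the $U_i$. The number $n$ may depend on $r$. Requiring $n=s+1$ gives the definition of $\asi(G)\leq s$, so $\fasi(G)\leq\asi(G)$.

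\begin{theorem}\label{main}
Let $G$ be a Borel multigraph with maximum degree $\Delta$ and $\fasi(G)<\infty$.
\begin{enumerate}
\item If $G$ is bipartite, then $\chi'_B(G)\leq\Delta+1$.
\item If $G$ is simple, then $\chi'_B(G)\leq\Delta+2$.
\item If $G$ is simple, $\Delta\geq3$, and $G$ contains no $K_{\Delta+1}$, then $\chi_B(G)\leq\Delta$.
\end{enumerate}
In (1) and (2), for any given $r$, the edges of the last color can be taken at pairwise distance greater than $r$.
\end{theorem}

Unlike the index itself, the fractional index is easy to bound for amenable groups. The next result is a form of the passage from uniform amenability to randomized hyperfiniteness studied by Elek and Tim\'ar. We include the short proof. Together with Theorem \ref{main}, it gives Theorems \ref{konig} and \ref{vb}.

\begin{theorem}[Essentially \cite{ET}]\label{amen}
If $G$ is carried by a Borel action of a countable amenable group, then $\fasi(G)\leq1$.
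\end{theorem}

Our first lemma also applies to tilings. For finite $K\subset\Gamma$, call a finite nonempty $F\subset\Gamma$ \emph{$(K,\delta)$-invariant} if $|KF\setminus F|\leq\delta|F|$. In a free action, a \emph{tile} of shape $F$ is a set $Fx$.

\begin{theorem}\label{tile}
Let $\Gamma\curvearrowright X$ be a free Borel action of a countably infinite amenable group, let $K\subset\Gamma$ be finite, and let $\delta>0$. There is a Borel partition of $X$ into tiles with finitely many shapes, each $(K,\delta)$-invariant. If $X$ is compact and zero-dimensional and the action is continuous, the tiling can be taken clopen.
\end{theorem}

This was proved off a null or meager set in \cite{tilings}, for groups of subexponential growth in \cite{DZ}, and for elementary amenable groups in \cite{KN}. We have not compared Theorem \ref{tile} with the most recent literature on dynamical comparison, and claim no priority for it.

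Finally, we do not know whether $\Delta+2$ can be lowered to $\Delta+1$ in Theorem \ref{vb}, or whether the Borel local lemma of \cite{BeW} extends to graphs of finite fractional index. We also leave open the question from \cite{dim} of whether $1<\asi(G)<\infty$ is possible. Theorem \ref{asi} shows that bipartite edge coloring cannot detect such a graph by requiring more than $\Delta+1$ colors.

\section{Proofs}

Arguments using $\asi$ treat the sets $U_i$ one at a time and lose something at each step. We have no bound on the number of steps, so we use an operation which loses nothing, namely canceling cycles inside finite pieces. What remains is a forest in every piece, and a vote among the pieces orients it. Cycle cancellation is a standard rounding device, used for hyperfinite graphings in \cite{BKS}. Passing from balanced orientations to colorings is a familiar strategy in distributed computing \cite{GS}; see \cite{BBN} for recent distributed work on bipartite $(\Delta+1)$-edge coloring.

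Distances, diameters, and balls $B(x,r)$ refer to $G$. A set is \emph{$r$-separated} if its distinct points are at distance greater than $r$. A multigraph on $X$ has \emph{bounded range} if the distances between the ends of its edges are bounded. By \cite{KST}, a Borel graph of maximum degree $D$ has a Borel $(D+1)$-coloring and a Borel maximal independent set. Choices among finitely many options are always made in a Borel way, using the Lusin--Novikov theorem.

\begin{proof}[Proof of Theorem \ref{amen}]
Let $S$ witness that $G$ is carried by $\Gamma\curvearrowright X$, with $1\in S=S^{-1}$, and fix $r$. Choose a finite nonempty $\Phi\subset\Gamma$ with $\sum_{g\in S^r}|\Phi g\,\triangle\,\Phi|\leq|\Phi|/2$. Put
\[A_x=\{(y,j)\in X\times\omega: j<|\{f\in\Phi:fx=y\}|\}.\]
Then $|A_x|=|\Phi|$ and $|A_{gx}\,\triangle\, A_x|\leq|\Phi g\,\triangle\,\Phi|$. Hence the intersection of the sets $A_{gx}$, $g\in S^r$, contains at least half of their union.

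Take a Borel map $c$ from $X$ to a finite set $N$ which is injective on each set $\Phi S^rx$. Given a linear order on $N\times\{0,\dots,|\Phi|-1\}$, let $h(x)$ be the element $(y,j)$ of $A_x$ for which $(c(y),j)$ is least. Let $U$ be the set of $x$ such that $h$ is constant on $S^rx$. Since $h$ is finite-to-one, $G^{\leq r}\res U$ is component finite. A point $x$ lies in $U$ whenever the least element of the union above lies in the intersection. This happens for at least half of the finitely many orders.
\end{proof}

From now on fix $G$ with $\fasi(G)<\infty$, and let $q=\fasi(G)+1$. We use the hypothesis in the following form.

\begin{quote}
$(*)$ If $H$ has bounded range, there are Borel equivalence relations $F_1,\dots,F_n$ on $X$ with finite classes such that the ends of each edge of $H$ are $F_i$-equivalent for at least $n/q$ values of $i$.
\end{quote}

Indeed, let $r$ bound the range of $H$, and take $U_1,\dots,U_n$ for $2r$. The $r$-neighborhoods of the components of $G^{\leq2r}\res U_i$ are finite and disjoint. Let these and the remaining singletons be the classes of $F_i$.

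Below, two parallel edges count as a cycle.

\begin{lemma}\label{vote}
Let $H$ be a locally finite Borel multigraph, and let $F_1,\dots,F_n$ be as in $(*)$. If no class of any $F_i$ contains a cycle of $H$, then $H$ has a Borel orientation with all out-degrees at most $2q$.
\end{lemma}

\begin{proof}
For each $i$, the edges of $H$ inside $F_i$-classes form a forest with finite components. Choose a root in each component and direct its edges toward the root. As $i$ varies, each edge of $H$ is directed at least $n/q$ times, so it receives one of its two directions at least $n/(2q)$ times. Give it such a direction. For each $i$ a vertex is the tail of at most one edge, so its final out-degree is at most $2q$.
\end{proof}

\begin{lemma}\label{split}
Let $H$ be a locally finite Borel multigraph of bounded range. Then $H$ has a Borel orientation in which each vertex $x$ has out-degree at least $\deg_H(x)/2-q$.
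\end{lemma}

\begin{proof}
Take $F_1,\dots,F_n$ from $(*)$. For $i=1,\dots,n$ in turn, choose in each $F_i$-class a maximal family of edge-disjoint cycles among the remaining edges, orient them cyclically, and remove them. Exactly half of the removed edges at each vertex are outgoing.

Orient the remaining multigraph $H'$ by Lemma \ref{vote}. Each $x$ has at least $\deg_{H'}(x)-2q$ incoming edges. Now let all vertices simultaneously reverse half of their incoming edges, rounding up.
\end{proof}

The next lemma is the only consequence of $(*)$ needed for the colorings. Its conclusion does not depend on the bounds for diameter and range.

\begin{lemma}\label{thin}
Let $\mathcal C$ be a Borel family of disjoint subsets of $X$ of bounded diameter. Let $J$ be a Borel graph of bounded range and maximum degree at most $D$. There is a Borel $J$-independent set $I\subset\bigcup\mathcal C$ such that
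\[|I\cap C|\geq4^{-D}|C|-2q\qquad\text{for all }C\in\mathcal C.\]
\end{lemma}

\begin{proof}
Write $J$ as a union of $2D$ Borel matchings, and start with $I=\bigcup\mathcal C$. For each matching in turn, we delete from $I$ one end of each of its edges that is still contained in $I$. If both ends are in the same member of $\mathcal C$, delete either one. The other edges define a multigraph on $\mathcal C$, which has bounded range once we represent each member by one of its points. Orient it by Lemma \ref{split}, and keep the end belonging to the tail.

A member of $\mathcal C$ which had $m$ points in $I$ now has at least $m/2-q$. Iterating $2D$ times gives the bound.
\end{proof}

We first use this to cut long paths at places far from each other and from earlier cuts.

\begin{lemma}\label{cut}
Let $P\subset G$ be Borel with maximum degree at most $2$, let $\rho\geq1$, and let $Z$ be a $4\rho$-separated Borel set. There are a $\rho$-separated Borel set $Z'\supset Z$ and a Borel choice of one edge of $P$ at each point of $Z'\setminus Z$ such that deleting these edges from $P$ leaves components of bounded size.
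\end{lemma}

\begin{proof}
Let $M$ bound the size of balls of radius $\rho$, and let $W$ be the set of points at distance greater than $\rho$ from $Z$. The balls $B(z,\rho)$, $z\in Z$, are disjoint and pairwise nonadjacent. Thus every connected set of $M+1$ vertices meets $W$.

Take a maximal Borel family $\mathcal Q$ of vertex-disjoint paths in $P$ with $L$ vertices each. Each has at least $\lfloor L/(M+1)\rfloor$ vertices in $W$. If $L$ is large enough in terms of $M$ and $q$, Lemma \ref{thin} with $J=G^{\leq\rho}$ gives a $\rho$-separated Borel subset of $W$ meeting every $Q\in\mathcal Q$. For each $Q$, add one such point of $Q$ to $Z$ and choose an edge of $Q$ at that point.

Consider a path in $P$ with $3L$ vertices. By maximality its middle third meets some $Q\in\mathcal Q$. As $P$ has maximum degree at most $2$, the path contains $Q$, and so contains a chosen edge.
\end{proof}

We turn to edge colorings, and may assume $\Delta\geq2$. Let $k=\Delta$ in case (1) of Theorem \ref{main}, and $k=\Delta+1$ in case (2). A \emph{partial coloring} is a proper coloring of some of the edges with the colors $0,\dots,k-1$. An \emph{$\alpha\beta$-chain} is a component of the spanning subgraph formed by the edges colored $\alpha$ or $\beta$. Its \emph{ends} are its vertices which miss $\alpha$ or $\beta$, and there are at most two. To \emph{flip} it is to exchange $\alpha$ and $\beta$ on it. This changes the sets of missing colors only at its ends.

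The \emph{view} from $x$ consists of the colors of the edges at $x$ and the sets of colors missing at the vertices of $B(x,1)$. An uncolored edge $e$ at $x$ is \emph{ready} if it can be added to the domain of the coloring by recoloring only edges at $x$. This depends only on the view from $x$. The following is the classical argument of K\H{o}nig and Vizing.

\begin{lemma}\label{fan}
Let $e$ be an uncolored edge at $x$, and let $\alpha$ be missing at $x$. There is a color $\beta\neq\alpha$, determined by $e$, $\alpha$, and the view from $x$, with the following property. Either $e$ is ready, or there is an $\alpha\beta$-chain $P$ avoiding $x$, with an end $v$ adjacent to $x$, such that each of these operations makes $e$ ready:
\begin{enumerate}
\item flipping $P$;
\item uncoloring any edge of $P$ and flipping the part of $P$ between $v$ and that edge.
\end{enumerate}
\end{lemma}

\begin{proof}
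Let $y_0$ be the other end of $e$, and assume $e$ is not ready. In the bipartite case, let $\beta$ be the least color missing at $v=y_0$. The $\alpha\beta$-chain of $v$ avoids $x$, since otherwise it would form an odd cycle with $e$. Either operation makes $\alpha$ missing at $v$.

In the simple case, let $\beta_i$ be the least color missing at $y_i$, and let $xy_{i+1}$ be the edge of color $\beta_i$ at $x$. Continue as long as this edge exists and the $\beta_i$ are distinct. Note that if $y_i$ misses $\beta_i$ for all $i<p$, and $y_p$ and $x$ miss a common color, then $e$ is ready: give $xy_p$ that color and give $xy_i$ the color $\beta_i$ for $i<p$. So every $\beta_i$ is present at $x$, and we stop with $\beta_m=\beta_j=:\beta$ for some $j<m$.

If the $\alpha\beta$-chain of $y_j$ avoids $x$, let $p=j$. Otherwise its ends are $x$ and $y_j$, so the chain of $y_m$ avoids both, and we let $p=m$. Take $v=y_p$. After either operation $y_p$ misses $\alpha$, the edges at $x$ are unchanged, and $y_i$ still misses $\beta_i$ for $i<p$.
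\end{proof}

Our inductive step colors a fixed fraction of the waiting edges in every region. As in \cite{QW}, long chains are truncated at edges that are set aside. We first arrange for one color to be missing at all the vertices under consideration, a device also used in fast edge coloring algorithms such as \cite{ABB}.

\begin{lemma}\label{round}
There are $b,c>0$, depending only on $\Delta$ and $q$, with the following property. Suppose we are given
\begin{itemize}
\item a Borel partial coloring;
\item a $2$-separated Borel set $A$, with a Borel choice of an uncolored edge $e_x$ at each $x\in A$;
\item a Borel family $\mathcal C$ of disjoint subsets of $A$ of diameter at most $D$;
\item a $4^{2k}\rho$-separated Borel set $Z$, where $\rho\geq D+4$.
\end{itemize}
Then there are a new Borel partial coloring and a $\rho$-separated Borel set $Z'\supset Z$ such that, for each $C\in\mathcal C$, at least $c|C|-b$ of the edges $e_x$ with $x\in C$ are colored. The only edges which become uncolored are one chosen edge at each point of $Z'\setminus Z$.
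\end{lemma}

\begin{proof}
Initially all points of $\bigcup\mathcal C$ are \emph{active}. There are two phases, each with one step for every color $\gamma\neq0$. Every step starts with the same preparation.

First apply Lemma \ref{cut} to the edges colored $0$ or $\gamma$, enlarging $Z$ and uncoloring the chosen edges. The separation of $Z$ drops by a factor of $4$, and the $0\gamma$-chains now have bounded size. Deactivate the points within distance $2$ of a new point of $Z$. Each $C$ is within distance $2$ of at most one new point, so it loses at most $\Delta^2+1$ active points. The views from the remaining active points have not changed.

Next join distinct active points $x,x'$ if some $0\gamma$-chain has one end in $B(x,1)$ and the other in $B(x',1)$. These balls are disjoint, so the resulting graph has maximum degree at most $\Delta+1$. It also has bounded range. Use Lemma \ref{thin} to shrink the active set to an independent set in this graph. This completes the preparation. In what follows an active point $x$ only flips a chain with an end in $B(x,1)$. No other active point can then flip a chain with an end in $B(x,1)$.

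In step $\gamma$ of the first phase, each active $x$ which misses $\gamma$ but not $0$ flips its own $0\gamma$-chain. The colors missing at an active point change only through its own flip, and it misses some color because $e_x$ is uncolored. So after this phase every active point misses $0$.

For each active $x$, let $\beta_x$ be the color given by Lemma \ref{fan} for $e_x$ and $\alpha=0$. In step $\gamma$ of the second phase, each active $x$ with $\beta_x=\gamma$ flips the chain from that lemma, if one is needed, and then colors $e_x$ by recoloring edges at $x$. To justify this, we check that no other point changes the view from an active $x$ whose edge is still uncolored. Their flips have no end in $B(x,1)$, so they preserve the missing colors there. They also avoid $x$, which misses $0$ and so is an end of its chain. Recoloring the edges at another point of $A$ affects no edge meeting $B(x,1)$. Thus $\beta_x$ is still the correct color when its step arrives, and the simultaneous changes give a partial coloring.

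At the end $e_x$ is colored for every active $x$. In one step, the number of active points in a set $C$ goes from $m$ to at least $4^{-\Delta-1}m-(\Delta^2+1+2q)$. There are fewer than $2k$ steps, so we can take $c=4^{-2k(\Delta+1)}$ and $b=2k(\Delta^2+1+2q)$.
\end{proof}

We can now prove the edge coloring bounds.

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
Fix $r\in\omega$. We must find a Borel partial coloring whose uncolored edges are at pairwise distance greater than $r$.

Partition the edges into Borel sets $E_1,\dots,E_t$, with $t$ depending only on $\Delta$, so that distinct edges in the same set are at distance greater than $2$. Choose an end of each edge as its \emph{anchor}. Let $m=\lfloor tb/c\rfloor+1$. We first show that for every $R$ we can leave at most $m$ uncolored edges anchored in each ball of radius $R$.

Partition $X$ into $2R$-separated Borel sets $X_1,\dots,X_p$, and let $M$ bound the size of balls of radius $R$. Start with the empty coloring and $Z=\emptyset$. For each $j\leq t$ and $i\leq p$, apply Lemma \ref{round} $M$ times. Each time, let $A$ be the set of anchors of the edges of $E_j$ that have never been colored, and let $\mathcal C=\{A\cap B(z,R):z\in X_i\}$. The total number $N=tpM$ of applications is known in advance, so in the $n$th we can use $\rho=4^{2k(N-n)}(2R+4)$.

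Whenever $|C|>b/c$, an application colors at least one of the edges anchored in $C$. So in the end each ball of radius $R$ contains the anchors of at most $b/c$ never-colored edges from each $E_j$. Every other uncolored edge was chosen at a point of the final set $Z$, and we make that point its anchor. Since $Z$ is $2R$-separated, the bound $m$ follows.

Choose $\ell$ so large that among any $\ell$ edges there is one at distance greater than $r$ from any given $m$ edges. Put $h=2\ell+r+2$, and take the coloring above for $R=mh$. Join two uncolored edges if their anchors are within distance $h$, and call the resulting components \emph{groups}. Each group has at most $m$ edges, since a connected set of $m+1$ would be anchored in a ball of radius $R$.

Consider one group, and treat its edges $e$ in turn, applying Lemma \ref{fan} at the anchor of $e$. If $e$ is ready, color it. If the chain $P$ has fewer than $\ell$ edges, flip it and color $e$. Otherwise, choose among the first $\ell$ edges of $P$ an edge $f$ at distance greater than $r$ from the group's currently uncolored edges. Uncolor $f$, flip the part of $P$ before it, and color $e$. The edge $f$ replaces $e$ in the group and is not treated again. At the end, the group's uncolored edges are at pairwise distance greater than $r$.

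All these changes take place within distance $\ell+1$ of the group's original anchors. For different groups these regions are at distance greater than $r$, and in particular are disjoint. So we can choose such a modification for each group and perform them all at once.
\end{proof}

For Brooks' theorem, recall that a \emph{Gallai tree} is a finite connected graph whose blocks are cliques and odd cycles. Suppose $A$ is a finite connected set and some vertices outside $A$ are properly colored with $\Delta$ colors. The coloring extends to $A$ in either of these cases:
\begin{enumerate}
\item[(a)] $G\res A$ is not a Gallai tree;
\item[(b)] some vertex of $A$ has degree less than $\Delta$, or has two neighbors of the same color outside $A$.
\end{enumerate}
Case (a) is the theorem of Borodin and of Erd\H{o}s, Rubin, and Taylor \cite{ERT}. In case (b), color greedily toward the special vertex. We will create vertices as in (b) by precoloring, following the distributed algorithms of \cite{GHKM,BBNo}.

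\begin{proof}[Proof of Theorem \ref{main}(3)]
By the finite Brooks theorem we may assume all components are infinite. Let $R$ be large in terms of $\Delta$ and $q$, and let $S$ be a maximal $2R$-separated Borel set. Call $z\in S$ \emph{tight} if $G\res B(z,R)$ is a Gallai tree whose vertices all have degree $\Delta$ in $G$.

Fix a tight $z$, and call distance from $z$ the \emph{level}. Geodesics in a Gallai tree are unique, so each $u\neq z$ in the ball has a unique parent. Let $B_u$ be the block containing the edge from $u$ to its parent. Call $u$ a \emph{fork} if it has two nonadjacent neighbors other than its parent.

Suppose $u$ has level between $1$ and $R-1$. It has at most $\Delta-1$ neighbors in $B_u$, so it lies in another block, and its neighbors in other blocks are its children. In particular $u$ is a fork if $B_u$ is not a single edge. Now suppose its level is at most $R-2$. If $u$ is not a fork, it forms a clique with its $\Delta-1$ children, and they are forks. If $u$ has only one child $u'$, then $B_{u'}$ is a single edge, so $u'$ has $\Delta-1\geq2$ children. It follows that the size of the set $C_z$ of forks at levels $R-5$ and $R-4$ grows at least exponentially with $R$.

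By Lemma \ref{thin} with $J=G^{\leq10}$, there is a $10$-separated Borel set $I\subset\bigcup C_z$ with at least two points in $C_z$ for every tight $z$. For each $u\in I$, choose nonadjacent neighbors $v_u,w_u$ other than its parent, and give both the color $0$. Let $G'$ be the graph induced on the uncolored vertices.

We claim that each finite component $A$ of $G'$ satisfies (a) or (b). Otherwise $A$ is a Gallai tree, and each of its vertices has degree $\Delta$ and at most one neighbor outside $A$. In particular $A\cap I=\emptyset$. Let $B$ be an end block of $A$, or $A$ itself if there is only one block. Then $B$ is $K_\Delta$, or $\Delta=3$ and $B$ is an odd cycle. The vertices of $B$ which are not cut vertices of $A$ form a connected set of size at least two, and each has a colored neighbor. Since $I$ is $10$-separated, these neighbors lie in a single pair $\{v_u,w_u\}$, say with $u\in C_z$. Thus $B\subset B(u,3)\subset B(z,R)$, and two vertices of $B$ are joined by a path with nonempty interior in $\{v_u,u,w_u\}$. So a block of $G\res B(z,R)$ properly contains $B$. This block cannot be a cycle, so it is a clique. Then $B=K_\Delta$ and $G$ contains $K_{\Delta+1}$, a contradiction.

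We can therefore color the finite components of $G'$. In its infinite components, take a maximal Borel family of disjoint connected sets of size $L$. For $L$ large, Lemma \ref{thin} gives a $10R$-separated Borel subset $Y$ of their union which meets each of them. Every uncolored vertex is within $G'$-distance $2L$ of $Y$. Color the vertices outside $Y$ greedily, in decreasing order of $G'$-distance from $Y$, splitting each distance class into finitely many Borel independent sets. Each has an uncolored neighbor when its turn comes. Now only $Y$ is uncolored.

For $y\in Y$, choose $z\in S$ within distance $2R$ and a geodesic $\pi$ from $y$ to $z$. If $z$ is not tight, then $A_y=\pi\cup B(z,R)$ satisfies (a) or (b). If $z$ is tight, consider the pairs $\{v_u,w_u\}$ for two points $u\in I\cap C_z$. They lie at levels $R-5$ to $R-3$, and any two vertices of $\pi$ at these levels are within distance $2$. So $\pi$ avoids one of the pairs, say $\{v_u,w_u\}$. Let $A_y$ be the union of $\pi$ and the geodesic from $z$ to $u$. It contains $u$ and avoids $v_u,w_u$, so it satisfies (b).

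In both cases $y\in A_y\subset B(y,3R)$. The sets $A_y$ are thus disjoint and pairwise nonadjacent. Uncolor them all, and extend the coloring to each.
\end{proof}

It remains to prove the tiling theorem.

\begin{proof}[Proof of Theorem \ref{tile}]
Fix $0<\eta\leq1/2$ with $\eta(1+12|K|)\leq\delta$. We use the following form of the Ornstein--Weiss theorem. There is a Borel family $\mathcal T$ of disjoint tiles, with finitely many shapes as invariant as we wish, such that $A=X\setminus\bigcup\mathcal T$ satisfies $|A\cap\Phi x|\leq\eta|\Phi|$ for all $x$ and all sufficiently invariant $\Phi$. For free actions on compact zero-dimensional spaces this holds with $\mathcal T$ clopen \cite[Theorem 3.13]{KS}. The Borel case follows because every free Borel action has an equivariant Borel map into a free subshift \cite{ST}. Take the shapes to be $(K,\eta)$-invariant and of size at least $1/\eta$, and fix a symmetric such $\Phi$.

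For $x\in A$ and $T\in\mathcal T$, put $f(x,T)=|T\cap\Phi x|$. Then
\[\sum_{T\in\mathcal T}f(x,T)\geq|\Phi|/2,\qquad \sum_{x\in A}f(x,T)=\sum_{y\in T}|A\cap\Phi y|\leq\eta|\Phi||T|.\]
Represent each tile by one of its points. The support of $f$ is then a bipartite graph carried by the action. By Theorem \ref{amen} it satisfies $(*)$ with $q=2$, say with relations $F_1,\dots,F_n$.

Treat $i=1,\dots,n$ in turn. While an $F_i$-class contains a cycle of the support, alternately increase and decrease $f$ around that cycle until a value becomes $0$. This preserves both sums and shrinks the support. By Lemma \ref{vote}, the final support has a Borel orientation with out-degrees at most $4$.

If $x\in A$ has an incoming edge, assign $x$ to the tile at the tail of such an edge. Otherwise $x$ has at most $4$ neighbors, and we assign it to a tile $T$ with $f(x,T)\geq|\Phi|/8$. Each $T$ receives at most $4+8\eta|T|\leq12\eta|T|$ points, all from $\Phi T$. The enlarged tiles partition $X$ and have finitely many shapes, which are $(K,\delta)$-invariant by the choice of $\eta$.

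In the compact zero-dimensional case, the map $c$ in the proof of Theorem \ref{amen} can be taken continuous. The classes of the $F_i$ then have bounded diameter and depend continuously on the point. Every later choice concerns a set of bounded diameter, and can be made using a continuous finite coloring that is injective on large balls. The resulting tiling is clopen.
\end{proof}

\end{document}
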